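\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Riem}{\mathcal{R}}
\newcommand{\euc}{\mathfrak{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{On the critical regularity of isometric maps\\ from curved manifolds in codimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

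\begin{document}
\maketitle

\begin{abstract}
By a theorem of Gromov, every Riemannian $n$-manifold can be folded isometrically into $\R^n$. We determine how regular the folding can be. If a compact manifold is not flat, then it has an almost everywhere isometric map into $\R^n$ of class $W^{1+s,p}$ if and only if $sp<2/3$. The threshold is the same in every dimension, and we settle the endpoint on both sides. Every short map is a uniform limit of isometric maps with differential in $B^{2/3}_{1,\infty}$, and for every isometric map the corresponding modulus of continuity is bounded from below by the integral of the cube root of the curvature. The lower bound adapts the small-ball method of Maor and Shachar \cite{MS19} to maps that change orientation. The construction composes infinitely many explicit pleatings.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Isometric maps in codimension zero}

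Let $(\M,g)$ be a smooth, compact, oriented Riemannian manifold of dimension $n\ge2$, possibly with boundary, and let $\Riem$ be its curvature tensor. We call a Lipschitz map $u:\M\to\R^n$ \emph{isometric} if
\begin{equation}\label{eq:iso}
u^*\euc=g\quad\text{almost everywhere},
\end{equation}
where $\euc$ is the Euclidean metric. Such a map has an \emph{orientation function}
\[
\sigma_u:=\operatorname{sign}\det du\in\{-1,1\}.
\]

If $\sigma_u$ is constant on an open set, then $g$ is flat there \cite[Theorem~2.2]{LP11}. So a curved body that is not allowed to fold has to stretch. The elastic cost of this stretching is studied in \cite{MS19}, and a sharp bound for the distortion of convex spherical regions was recently found in \cite{Pet26}.

Once folds are allowed, curvature is no longer an obstruction. Gromov \cite[Section~2.4.11]{Gro86} showed that short (that is, $1$-Lipschitz) maps can be approximated uniformly by isometric ones, which may even be chosen to preserve the length of every curve. Other proofs are given in \cite{Pet11,KSS15}. These maps must change orientation in every open set where $\Riem\ne0$, and the proofs give no regularity beyond Lipschitz continuity. We ask how much more regularity is possible.

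\subsection{Thresholds between flexibility and rigidity}

Equation \eqref{eq:iso} is one of the model problems of convex integration \cite{DS17}. A central question in that theory is to locate the regularity at which the abundance of solutions ends. We recall the results closest to ours.

\paragraph{Fluids and positive codimension}
For energy conservation in the Euler equations the threshold is Onsager's exponent $1/3$ \cite{CET94,Ise18}. For $C^{1,\alpha}$ isometric embeddings in codimension one there is flexibility for small $\alpha$, and convex surfaces are rigid for $\alpha>2/3$; see \cite{CDS12} and the references there. The latter is a H\"older exponent, and its origin differs from that of the exponent found below.

\paragraph{Codimension zero, flat metrics}
Explicit origami solutions of $du\in O(n)$ were constructed in \cite{DMP08}. The threshold question for differential inclusions of this type was taken up in \cite{RZZ18,RTZ19}. The first of these papers produces solutions in $W^{1+s,p}$ for small $sp$, for a class of inclusions that contains $O(2)$ and $O(3)$. The second bounds the possible regularity by means of energy scaling laws.

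\paragraph{Codimension zero, curved metrics}
Solutions exist in $W^{1,\infty}$. They do not exist in $W^{1+s,p}$ when $sp\ge1$, because a two-valued function in $W^{s,p}$ is then locally constant \cite{BBM00}. We know of no earlier result in the range $0<sp<1$.

\subsection{Main results}

For a bounded function $\phi$ on $\M$ and $\ell>0$, set
\[
\omega(\phi,\ell):=\int_\M\frac1{\Vol B_\ell(x)}\int_{B_\ell(x)}|\phi(y)-\phi(x)|\,d\Vol(y)\,d\Vol(x).
\]
The Besov space $B^{s}_{1,\infty}$, $0<s<1$, is defined by the condition $\omega(\phi,\ell)=O(\ell^s)$. For $du$ this condition is understood in local coordinates. Our first theorem says that curvature forces a definite amount of folding at every small scale.

\begin{theorem}\label{thm:lower}
There is $c>0$, depending only on $n$, such that every isometric map $u:\M\to\R^n$ satisfies
\[
\liminf_{\ell\to0}\ \ell^{-2/3}\,\omega(\sigma_u,\ell)\ \ge\ c\int_\M|\Riem|^{1/3}\,d\Vol .
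\]
\end{theorem}

The second theorem says that this rate is attained, and that the approximation property of Gromov's theorem holds at the critical regularity.

\begin{theorem}\label{thm:upper}
Let $f:\M\to\R^n$ be smooth with $f^*\euc<g$, and let $\e>0$. Then there is an isometric map $u:\M\to\R^n$ such that
\[
\|u-f\|_\infty\le\e,\qquad u=f\ \text{ on }\partial\M,\qquad du\in B^{2/3}_{1,\infty}.
\]
\end{theorem}

Every short map is a uniform limit of maps $f$ as above, as one sees by scaling and smoothing. Together the two theorems give the threshold in the Sobolev scale.

\begin{corollary}\label{cor}
Assume that $g$ is not flat, and let $0<s<1$ and $1\le p<\infty$. If $sp<2/3$, then every short map $\M\to\R^n$ is a uniform limit of isometric maps of class $W^{1+s,p}$. If $sp\ge2/3$, then there is no isometric map of this class.
\end{corollary}

\begin{remark}
For the Euclidean metric on a cube, the first step of our construction already gives solutions for all $sp<1$ (see the end of Section~\ref{sec:construction}). Thus it is curvature that lowers the threshold from $1$ to $2/3$.
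\end{remark}

The exponent can be guessed as follows. A ball of radius $r$ differs from a flat one by a relative error $|\Riem|r^2$. A pleat that absorbs this error has width $\ell=|\Riem|r^3$, and it occupies a fraction $|\Riem|r^2=|\Riem|^{1/3}\ell^{2/3}$ of the ball.

The proof of Theorem~\ref{thm:lower} follows the scheme of Maor and Shachar \cite{MS19}. One shows that a map on a small ball is nearly rigid, linearizes so that $\Riem$ appears as a prescribed strain, observes that this strain violates the Saint-Venant compatibility condition, and adds up the contributions of the balls. Their energy penalizes a change of orientation by its volume. Here we need to count thin pleats by their area, so we work with the two scales $r$ and $\ell$ at once. On the scale $\ell$ we use the rigidity theorem of \cite{FJM02}, together with the mollification identity of \cite{CET94,CDS12}. On the scale $r$ we pull back straight segments from the image, an idea taken from the multi-well rigidity estimates of \cite{CS06,JL13}.

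For Theorem~\ref{thm:upper} we compose isometric maps between successive piecewise flat approximations of $g$, as in \cite{Pet11}. The quantitative input is a formula for a single pleating, based on Minty's parametrization of monotone graphs \cite{Min62}. In the plane it is related to the origami tessellations built from reciprocal diagrams \cite{LB11}.

\paragraph{Open questions}
\begin{enumerate}
\item Theorem~\ref{thm:lower} applies in particular to maps that preserve the length of every curve. The maps in Theorem~\ref{thm:upper} satisfy \eqref{eq:iso}, but they shorten some curves lying in a null set. Can this be avoided at the same regularity?
\item What is the best constant in Theorem~\ref{thm:lower} for surfaces, and does it depend on the sign of the curvature?
\end{enumerate}

\paragraph{Structure of this paper}
Section~\ref{sec:local} treats a single small ball (Theorem~\ref{thm:local}) and deduces Theorem~\ref{thm:lower}. Section~\ref{sec:construction} states the properties of the pleatings, derives Theorem~\ref{thm:upper} and Corollary~\ref{cor} from them, and then constructs the pleatings.

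\section{Folding of shrinking balls}\label{sec:local}

Fix an isometric map $u$, and an interior point $p\in\M$ with $\Riem_p\neq0$. We use the following notation.
\begin{itemize}
\item In this section the constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $n$. All estimates are for sufficiently small $\ell$, where the smallness may depend on $g$ and $p$.
\item We denote by $m_\ell(x)$ the average of $|\sigma_u(y)-\sigma_u(x)|$ over $y\in B_\ell(x)$. Thus $\omega(\sigma_u,\ell)=\int_\M m_\ell\,d\Vol$.
\item The radius $r=r_\ell(p)$ and the small parameter $\eta$ are defined by
\[
\ell=3|\Riem_p|r^3,\qquad \eta=|\Riem_p|r^2=|\Riem_p|^{1/3}(\ell/3)^{2/3}.
\]
\item We take normal coordinates at $p$ and rescale both the domain and the target by $1/r$. The rescaled objects are still called $u$, $\sigma_u$ and $g$, and $d$ is the distance of the rescaled metric. We write $B_t$ for the Euclidean ball of radius $t$ about $0$, and $B(x,t)$ for the one about $x$.
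\item $S$ is the quadratic form on bivectors defined by $\Riem_p/|\Riem_p|$, so that $S(X\wedge Y)=|\Riem_p|^{-1}\langle\Riem_p(X,Y)Y,X\rangle$.
\end{itemize}
The balls $B_t$, $t\le5$, are geodesically convex. The standard expansions in normal coordinates give, uniformly on $B_5$,
\begin{equation}\label{eq:normal}
|g-\Id|+|\nabla g|\le C\eta,\qquad d(x,y)^2=|x-y|^2-\frac\eta3S(x\wedge y)+o(\eta).
\end{equation}

\begin{theorem}\label{thm:local}
There is $\e>0$, depending only on $n$, such that for all sufficiently small $\ell$,
\[
r^{-n}\int_{B_{5r}(p)}m_\ell\,d\Vol>\e\eta .
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:local} (the local bound)}

Let $\e>0$ be small, and suppose that
\begin{equation}\label{eq:contra}
r^{-n}\int_{B_{5r}(p)}m_\ell\,d\Vol\le\e\eta
\end{equation}
along a sequence $\ell\to0$. We may assume that $\eta\le\e$. Let $\rho_\eta$ be a standard mollifier supported in $B_\eta$, and define on $B_4$
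\[
v:=\rho_\eta*u,\qquad e:=|dv^Tdv-g|,
\]
using the operator norm.

\subsubsection{Rigidity on the scale of the folds}

\begin{lemma}\label{lem:moll}
The function $e$ is $(C/\eta)$-Lipschitz, $dv^Tdv\le(1+C\eta^2)g$, and $\int_{B_4}e\le C\e\eta$.
\end{lemma}

\begin{proof}
The first claim follows from $|dv|\le C$ and $|D^2v|\le C/\eta$. Since $du^Tdu=g$ almost everywhere,
\begin{equation}\label{eq:cov}
(dv^Tdv)(x)=(\rho_\eta*g)(x)-\int\rho_\eta(x-y)\big(du(y)-dv(x)\big)^T\big(du(y)-dv(x)\big)\,dy .
\end{equation}
The last integral is a nonnegative matrix, and $\rho_\eta*g=g+O(\eta^2)$ by \eqref{eq:normal}. This proves the second claim.

The rigidity theorem \cite[Theorem~3.1]{FJM02} states that for a ball $B$ and $w\in W^{1,2}(B;\R^n)$ there is $Q\in SO(n)$ with $\int_B|dw-Q|^2\le C\int_B\dist^2(dw,SO(n))$. Let $\mu(x)\le1/2$ be the fraction of $B(x,\eta)$ on which $\sigma_u$ takes its less frequent value. Compose $u$ with a reflection, if necessary, so that this value is $-1$. Then $\dist(du,SO(n))\le C\eta$ where the orientation is positive, and it is bounded elsewhere. Hence, for some $Q\in O(n)$,
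\[
\eta^{-n}\int_{B(x,\eta)}|du-Q|^2\le C(\mu(x)+\eta^2).
\]
The trace of the last integral in \eqref{eq:cov} can only increase when its mean $dv(x)$ is replaced by $Q$. Therefore $e\le C(\mu+\eta^2)$.

The average of $|\sigma_u(y)-\sigma_u(z)|$ over $y,z\in B(x,\eta)$ equals $4\mu(x)(1-\mu(x))\ge2\mu(x)$. Before rescaling, such points $y,z$ are at distance less than $3\eta r=\ell$. By Fubini's theorem and \eqref{eq:contra}, $\int_{B_4}\mu\le C\e\eta$, and the third claim follows.
\end{proof}

\subsubsection{Rigidity on the scale of the ball}

The map $v$ may still fold, so we cannot apply \cite{FJM02} to it on $B_4$. We show instead that it nearly preserves most distances.

\begin{lemma}\label{lem:pairs}
If $\e$ is small, then all pairs $(x,y)\in B_1\times B_1$ outside a set of measure $C\sqrt\e$ satisfy
\begin{equation}\label{eq:good}
\big||v(x)-v(y)|^2-d(x,y)^2\big|\le C\sqrt\e\,\eta .
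\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:moll}, $|v(x)-v(y)|\le d(x,y)+C\eta^2$ for all pairs. It remains to prove a lower bound for most pairs.

On the open set $G=\{x\in B_4:e(x)<1/4\}$ the matrix $dv$ is invertible, with $|dv^{-1}|\le5/4$ in operator norm. For a unit vector $\xi$ and $x\in B_1\cap G$, let $\gamma:[0,T)\to G$ be the maximal solution, with $T\le2$, of
\[
\gamma'=dv(\gamma)^{-1}\xi,\qquad\gamma(0)=x .
\]
Then $v(\gamma(t))=v(x)+t\xi$, and $\gamma$ stays in $B_{7/2}$. Put $I(x,\xi)=\int_0^Te(\gamma(t))\,dt$.

Locally, $v$ conjugates this flow to a translation. So the flow preserves the measure $|\det dv|\,dx$, which is comparable to $dx$ on $G$. Its time-$t$ maps are injective, and therefore
\[
\int_{B_1\cap G}I(x,\xi)\,dx\le C\int_Ge\le C\e\eta .
\]
Call $(x,\xi)$ \emph{admissible} if $e(x)<1/8$ and $I(x,\xi)\le\sqrt\e\,\eta$. Let $b(x)$ be the fraction of directions $\xi$ that are not admissible at $x$. Markov's inequality gives $\int_{B_1}b\le C\sqrt\e$.

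Let $(x,\xi)$ be admissible. If $T<2$, then $e(\gamma(t))\to1/4$ as $t\to T$. Since $e$ is $(C/\eta)$-Lipschitz, this would give $I(x,\xi)\ge c\eta$, which is false for small $\e$. Hence $T=2$. Moreover $|\gamma'|_g\le1+Ce(\gamma)$, so $d(x,\gamma(t))\le t+C\sqrt\e\,\eta$. Thus $\gamma(t)$ lies, for every $t<2$, in the set
\[
Y_x:=\big\{y\in B_4:\ |v(y)-v(x)|<2,\quad d(x,y)\le|v(y)-v(x)|+C\sqrt\e\,\eta\big\}.
\]
It follows that $|v(Y_x)|\ge(1-b(x))|B_2|$. Since $|\det dv|\le1+C\eta$, we get $|Y_x|\ge(1-b(x)-C\eta)|B_2|$. On the other hand, $Y_x\subset B(x,2+C\eta)$. Hence
\[
|B_1\setminus Y_x|\le|B(x,2)\setminus Y_x|\le C(b(x)+\eta).
\]
Integrating over $x\in B_1$ completes the proof.
\end{proof}

We call a pair \emph{good} if it satisfies \eqref{eq:good}.

\begin{lemma}\label{lem:affine}
If $\e$ is small, there is an affine map $a$ such that $|v-a|\le C\eta$ on $B_1$, outside a set of measure $C\sqrt\e$.
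\end{lemma}

\begin{proof}
Choose independent random points $z_0,\dots,z_n$, uniformly in balls of small radius $c$ around the vertices of a fixed nondegenerate simplex in $B_{1/2}$. By Lemma~\ref{lem:pairs} and Markov's inequality, there is a choice for which all pairs $(z_i,z_j)$ are good, and all pairs $(z_i,x)$ are good for $x$ outside a set of measure $C\sqrt\e$.

Let $Z$ and $V$ be the matrices with columns $z_i-z_0$ and $v(z_i)-v(z_0)$. Good pairs satisfy $|v(x)-v(y)|^2=|x-y|^2+O(\eta)$. By polarization, for $x$ as above,
\[
V^TV=Z^TZ+O(\eta),\qquad V^T(v(x)-v(z_0))=Z^T(x-z_0)+O(\eta).
\]
The first equation gives $|V^{-1}|\le C$. The second then gives the claim, with $a(x)=v(z_0)+V^{-T}Z^T(x-z_0)$.
\end{proof}

\subsubsection{The curvature obstruction}

We use the parallelogram law as an integrated form of the Saint-Venant condition. Choose $x,X,Y$ independently and uniformly in $B_{1/3}$, and set
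\[
x_1=x,\qquad x_2=x+X,\qquad x_3=x+X+Y,\qquad x_4=x+Y.
\]
For a symmetric function $\psi$ of two points, let $\Pi[\psi]$ be its sum over the four sides of this parallelogram minus its sum over the two diagonals.

Each pair $(x_i,x_j)$, $i\ne j$, has a bounded probability density on $B_1\times B_1$. So, with probability at least $1-C\sqrt\e$, all six pairs are good and $|v(x_i)-a(x_i)|\le C\eta$ for all $i$. In this event,
\[
\Pi\big[|v(\cdot)-v(\cdot)|^2\big]=|v(x_1)-v(x_2)+v(x_3)-v(x_4)|^2=O(\eta^2),
\]
and hence $|\Pi[d^2]|\le C\sqrt\e\,\eta$.

We now compute $\Pi[d^2]$ from \eqref{eq:normal}. The Euclidean term contributes zero. With $\alpha=x\wedge X$, $\beta=x\wedge Y$ and $\zeta=X\wedge Y$, the curvature term is $-\eta/3$ times
\[
S(\alpha)+S(\beta+\zeta)+S(\alpha-\zeta)+S(\beta)-S(\alpha+\beta)-S(\beta-\alpha+\zeta)=S(\zeta).
\]
Thus $|S(X\wedge Y)|\le C\sqrt\e+o(1)$ with probability at least $1-C\sqrt\e$. Since $S(X\wedge Y)$ is bounded, letting $\ell\to0$ gives
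\[
\mathbb E\,|S(X\wedge Y)|\le C\sqrt\e .
\]
Sectional curvatures determine the curvature tensor, so the left-hand side is a norm on the finite-dimensional space of algebraic curvature tensors. It is evaluated here at a unit tensor, and is therefore at least $c$. This is a contradiction when $\e$ is small in terms of $n$, and Theorem~\ref{thm:local} follows. \qed

\subsection{Proof of Theorem~\ref{thm:lower} (summing over balls)}

Let $K$ be a compact subset of the interior of $\M$ on which $\Riem\ne0$, and put
\[
J_\ell(p):=r_\ell(p)^{-n}\int_{B_{5r_\ell(p)}(p)}m_\ell\,d\Vol,\qquad p\in K.
\]
Theorem~\ref{thm:local} gives $\liminf_{\ell\to0}\ell^{-2/3}J_\ell(p)\ge c|\Riem_p|^{1/3}$ for each $p\in K$.

The function $|\Riem|$ is continuous and bounded away from zero on $K$. So for small $\ell$, the radii of those balls $B_{5r_\ell(p)}(p)$, $p\in K$, that contain a given point differ by at most a factor of $2$. Fubini's theorem then gives $\int_KJ_\ell\,d\Vol\le C\omega(\sigma_u,\ell)$. By Fatou's lemma,
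\[
\liminf_{\ell\to0}\ell^{-2/3}\omega(\sigma_u,\ell)\ge c\int_K|\Riem|^{1/3}\,d\Vol .
\]
Taking the supremum over $K$ proves the theorem. \qed

\section{Isometric maps of critical regularity}\label{sec:construction}

It suffices to prove Theorem~\ref{thm:upper} on a cube. Indeed, take a smooth triangulation of $\M$, and divide each simplex into $n+1$ pieces according to the largest barycentric coordinate. Each piece is diffeomorphic to a closed cube. The maps constructed on the pieces equal $f$ on the common faces, so they fit together. Pairs of points in different pieces contribute only $O(\ell)$ to $\omega(du,\ell)$.

We use the following notation.
\begin{itemize}
\item $\Omega=(0,1)^n$, and $g$ and $f$ are smooth near $\overline\Omega$, with $f^*\euc<g$.
\item The parameters $r_0$ and $\lambda\le1/2$ are reciprocals of integers. We set $r_k=\lambda^kr_0$ and $t_{k,j}=2^{-j}r_k$ for $k,j\ge0$. The family of open cubes of the grid of side $r_k$ in $\Omega$ is $\Q_k$.
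\item $N_a(E)$ is the closed $a$-neighborhood of a set $E\subset\R^n$. A covering argument gives $|N_{La}(E)|\le C(n,L)|N_a(E)|$ for $L\ge1$. We use this to change radii by constant factors.
\end{itemize}

\begin{proposition}\label{prop:stages}
There are constants $C_1,C_2$, independent of $r_0$ and $\lambda$, such that the following holds for all small $r_0$ and all $\lambda$. There are metrics $g_k$, smooth on each cube of $\Q_k$, with $g/4\le g_k\le4g$ and $g_k\to g$ uniformly. There are Lipschitz maps $F_0:\overline\Omega\to\R^n$ and $F_k:\overline\Omega\to\overline\Omega$, $k\ge1$, with these properties.
\begin{enumerate}
\item $F_0^*\euc=g_0$ and $F_k^*g_{k-1}=g_k$ almost everywhere. On $\partial\Omega$ we have $F_0=f$ and $F_k=\id$.
\item $|F_0-f|\le C_2r_0$ and $|F_k-\id|\le C_2r_{k-1}^2r_k$.
\item $|F_k^{-1}(E)|\le C_1|E|$ for every Borel set $E$ and every $k\ge1$.
\item For $k,j\ge0$ there are closed sets $K_k$ and $\Sigma_{k,j}$, with $\varrho_k:=\dist(\cdot,K_k)\le r_k$ on $\Omega$, such that
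\begin{equation}\label{eq:sizes}
|N_{t_{k,j}}(K_k)|\le C2^{-9j/10},\qquad
|N_a(\Sigma_{k,j})|\le C\frac a{t_{k,j}}2^{-9j/10}\quad(0<a\le t_{k,j}).
\end{equation}
For almost every $x\in\Omega$ with $t_{k,j+1}<\varrho_k(x)\le t_{k,j}$:
\begin{enumerate}
\item $|dF_k(x)-\Id|\le Cr_k^2$, unless $\dist(x,\Sigma_{k,j})\le Cr_k^2t_{k,j}$;
\item if $\ell\le ct_{k,j}$ and $\dist(x,\Sigma_{k,j})>\ell$, then $F_k$ is smooth on $\overline{B(x,\ell)}$, with $|D^2F_k|\le C$ there.
\end{enumerate}
Here $c,C>0$ are independent of $k$ and $j$, but may depend on $g,f,r_0,\lambda$.
\end{enumerate}
\end{proposition}

The set $\Sigma_{k,j}$ contains the creases of $F_k$ at distance about $t_{k,j}$ from $K_k$, where the creases accumulate. The proposition is proved in Section~\ref{sec:pleats}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $\lambda$ so small that $C_1\le\lambda^{-3/10}$, and define
\[
u_m:=F_0\circ F_1\circ\dots\circ F_m,\qquad\Phi_{k,m}:=F_{k+1}\circ\dots\circ F_m,\qquad\Phi_{m,m}:=\id .
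\]
By part 3, preimages of null sets under these inner compositions are null, so the chain rule holds almost everywhere. By part 1, $u_m^*\euc=g_m$ and $\Phi_{k,m}^*g_k=g_m$. In particular, all these maps have a common Lipschitz constant $L$, which depends only on $g$. By part 2, $u_m$ converges uniformly to a map $u$. We have $u=f$ on $\partial\Omega$, and $\|u-f\|_\infty\le\e$ once $r_0$ is small. Fix such an $r_0$.

Write $G_k=dF_k\circ\Phi_{k,m}$, so that $du_m=G_0G_1\cdots G_m$. Every product of consecutive factors is bounded by $L$ in operator norm. A telescoping sum therefore gives
\[
|du_m(x+z)-du_m(x)|\le C\sum_{k=0}^m|G_k(x+z)-G_k(x)| .
\]
We estimate each term by Lemma~\ref{lem:factor} below, and obtain
\begin{equation}\label{eq:besov}
\int_{\Omega\cap(\Omega-z)}|du_m(x+z)-du_m(x)|\,dx
\le C\sum_{r_k^3\le|z|}r_k^2+C|z|^{4/5}\sum_{r_k^3>|z|}r_k^{-2/5}\le C|z|^{2/3},
\end{equation}
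uniformly in $m$. By the Kolmogorov--Riesz theorem, $du_m\to du$ in $L^1$. Hence $u^*\euc=\lim g_m=g$ almost everywhere, and $du$ also satisfies \eqref{eq:besov}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the maps of Theorem~\ref{thm:upper}, $du$ is bounded, so the $p$-th power of its $L^p$ modulus of continuity is $O(\ell^{2/3})$. This gives $du\in W^{s,p}$ whenever $sp<2/3$.

Conversely, let $u$ be isometric with $du\in W^{s,p}$. In oriented coordinates $\sigma_u=\det du/\sqrt{\det g}$, so $\sigma_u\in W^{s,p}$. Since $\sigma_u$ takes only the values $\pm1$, this implies $\int_0^1\omega(\sigma_u,\ell)\ell^{-1-sp}\,d\ell<\infty$. By Theorem~\ref{thm:lower}, either $sp<2/3$ or $g$ is flat.
\end{proof}

\subsection{Proofs regarding the composition}

In this subsection $r_0$ and $\lambda$ are fixed as above, and constants are independent of $k$ and $m$. The later maps can multiply the measure of a set by $C_1$ at each step. The next lemma shows that only those steps matter whose pleats are wider than the set.

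\begin{lemma}\label{lem:preimage}
For $0\le k\le m$, $E\subset\R^n$ and $a>0$,
\[
|\Phi_{k,m}^{-1}(N_a(E))|\le C\,(1+r_k^3/a)^{1/10}\,|N_a(E)| .
\]
\end{lemma}

\begin{proof}
For $k\le i\le m$ we have $\Phi_{k,m}=\Phi_{k,i}\circ\Phi_{i,m}$ and $|\Phi_{i,m}-\id|\le Cr_i^3$. Hence $|\Phi_{k,m}-\Phi_{k,i}|\le C_3r_i^3$ for some constant $C_3$. Let $i$ be the first index in $[k,m]$ with $C_3r_i^3\le a$, or $i=m$ if there is none. Then
\[
\Phi_{k,m}^{-1}(N_a(E))\subset\Phi_{k,i}^{-1}(N_{2a}(E)).
\]
The right-hand side has measure at most $C_1^{i-k}|N_{2a}(E)|$, and $C_1^{i-k}\le(r_k^3/r_i^3)^{1/10}$ by the choice of $\lambda$. Finally, either $i=k$ or $r_i^3\ge ca$.
\end{proof}

\begin{lemma}\label{lem:factor}
For $0\le k\le m$ and $z\in\R^n$,
\[
\int_{\Omega\cap(\Omega-z)}|G_k(x+z)-G_k(x)|\,dx\le Cr_k^2\min\big\{1,(|z|/r_k^3)^{4/5}\big\}.
\]
\end{lemma}

\begin{proof}
We drop the indices $k$ and $m$. Lemma~\ref{lem:preimage} and \eqref{eq:sizes} give
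\[
|\Phi^{-1}(N_{t_j}(K))|\le C2^{-4j/5},\qquad|\Phi^{-1}(N_{Cr^2t_j}(\Sigma_j))|\le Cr^22^{-4j/5}.
\]
Since $G$ is bounded, part 4(a) implies that for every $J\ge0$,
\begin{equation}\label{eq:tail}
\int_{\{\varrho\circ\Phi\le t_J\}}|G-\Id|\le Cr^22^{-4J/5}+C\sum_{j\ge J}r^22^{-4j/5}\le Cr^22^{-4J/5}.
\end{equation}
The case $J=0$ gives the bound $Cr^2$ for every $z$.

Let $\ell=L|z|$, and let $c$ be the constant of part 4(b). It remains to treat $0<\ell\le cr^3$. Let $J$ be the largest integer with $\ell\le cr^2t_J$, so that $2^{-J}$ is comparable to $\ell/r^3$. The points $\Phi(x)$ and $\Phi(x+z)$ are at distance at most $\ell$. If $\varrho\le t_J$ at both of them, we use \eqref{eq:tail}.

Otherwise one of them satisfies $t_{j+1}<\varrho\le t_j$ for some $j<J$. Then $\ell\le ct_j$. By part 4(b), $|G(x+z)-G(x)|\le C\ell\le Cr^22^{-J}$, unless this point lies in $N_\ell(\Sigma_j)$. The exceptional $x$ have total measure at most
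\[
2\sum_{j<J}|\Phi^{-1}(N_\ell(\Sigma_j))|\le C2^{J/10}\sum_{j<J}\frac\ell r\,2^{j/10}\le Cr^22^{-4J/5}.
\]
Each contribution is thus at most $Cr^22^{-4J/5}\le Cr^2(|z|/r^3)^{4/5}$.
\end{proof}

\subsection{Proofs regarding the pleatings}\label{sec:pleats}

We first solve the flat problem with linear boundary values.

\begin{lemma}\label{lem:block}
Let $\Delta\subset\R^n$ be a bounded open set and $\varrho=\dist(\cdot,\partial\Delta)$. Let $0<\delta<1$ and $\Lambda\ge1$. Let $A$ be a matrix with singular values in $[1-\Lambda\delta,1-\delta]$, and write $A=O\sqrt{A^TA}$ with $O\in O(n)$. Then there is a $1$-Lipschitz map $H:\R^n\to\R^n$ such that:
\begin{enumerate}
\item $H(x)=Ax$ outside $\Delta$, and $|H(x)-Ax|\le\delta\varrho(x)$ in $\Delta$.
\item For each $x_0\in\Delta$ there are at most $C(n,\Lambda)$ hyperplanes that cut the ball $B(x_0,\varrho(x_0)/24)$ into pieces, on each of which $H$ is a Euclidean isometry.
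\item At the points of this ball that are farther than $\delta\varrho(x_0)$ from all these hyperplanes, $dH=O$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $O=\Id$. Let $P=(\Id-A)(\Id+A)^{-1}$ and $T=\Id+P$. Then $P$ is symmetric, with eigenvalues in $[\delta/2,\min\{1,\Lambda\delta\}]$, and $A=(\Id-P)T^{-1}$. Put $U=T^{-1}\Delta$ and $\tau=\dist(\cdot,\partial U)$. For $y\in U$ we have $\tau(y)\le\varrho(Ty)\le2\tau(y)$.

Let $\kappa=(8\Lambda\sqrt{2\Lambda})^{-1}$. By subdividing the Whitney cubes of $U$, we find a set $\Gamma\subset U$ with two properties: every $y\in U$ is within $\kappa\tau(y)$ of $\Gamma$, and $B(y,\tau(y)/2)$ contains at most $C(n,\Lambda)$ points of $\Gamma$. Define the convex function
\[
\varphi(y):=\max_{z\in\Gamma\cup(\R^n\setminus U)}\Big(Pz\cdot y-\frac12Pz\cdot z\Big).
\]
The set $J(y)$ of maximizers consists of the points $z$ closest to $y$ in the norm $(Pw\cdot w)^{1/2}$. For $y\notin U$, the function $\varphi$ touches $\frac12Py\cdot y$ from below, so $\partial\varphi(y)=\{Py\}$. For $y\in U$ we have
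\[
J(y)\subset\Gamma\cap\overline{B(y,\tau(y)/(8\Lambda))},\qquad\partial\varphi(y)=P\conv J(y).
\]

Every $x\in\R^n$ can be written uniquely as $x=y+\pi$ with $\pi\in\partial\varphi(y)$: the point $y$ is the minimizer of $\varphi(y)+\frac12|x-y|^2$. We define
\[
H(x):=y-\pi .
\]
Monotonicity, $(y-y')\cdot(\pi-\pi')\ge0$, shows that $H$ and $x\mapsto y$ are $1$-Lipschitz.

If $x\notin\Delta$, then $y=T^{-1}x$ and $H(x)=Ax$. If $x\in\Delta$, then $y\in U$ and $\pi=Py+q$ with $|q|\le\delta\tau(y)/8$. In this case
\[
x=Ty+q,\qquad H(x)=A(x-q)-q,\qquad\tau(y)/2\le\varrho(x)\le3\tau(y).
\]
This proves part 1.

Let $x\in B(x_0,\varrho(x_0)/24)$, and let $y,y_0$ correspond to $x,x_0$. Then $|y-y_0|\le\tau(y_0)/8$, so $J(y)\subset\Gamma_0:=\Gamma\cap B(y_0,\tau(y_0)/2)$. Hence $H$ does not change on this ball if the maximum defining $\varphi$ is taken over $\Gamma_0$ only. We make this replacement.

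For nonempty $J\subset\Gamma_0$, let $V_J$ be the polyhedron of those $y$ for which all points of $J$ are maximizers. The polyhedra $V_J+P\conv J$ cover $\R^n$. Their number, and the numbers of their facets, are bounded in terms of $n$ and $\#\Gamma_0$. For $z,z'\in J$, the function $P(z-z')\cdot y$ is constant on $V_J$. Thus $(y-y')\cdot(\pi-\pi')=0$ for $y,y'\in V_J$ and $\pi,\pi'\in P\conv J$. This means that $H$ preserves distances on $V_J+P\conv J$, and part 2 follows.

If $J(y)=\{z\}$, then $H(x')=x'-2Pz$ for $x'$ near $x$. Otherwise $y$ lies on the hyperplane $W$ where two of the affine functions agree, and $\dist(x,TW)\le|q|\le\delta\varrho(x_0)$. Adding these finitely many hyperplanes $TW$ to the list gives part 3.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stages}]
In Steps 1--3, constants depend only on $g$ and $n$ when $k\ge1$, and also on $f$ when $k=0$.

\emph{Step 1: flat models.}
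Let $\theta_k=C_0r_k^2$, where $C_0$ is a large constant chosen below and $r_0$ is small in terms of $C_0$. For $Q\in\Q_k$ with center $x_Q$, identify the tangent space at $x_Q$ isometrically with $\R^n$, and set
\[
\psi_Q:=(1-\theta_k)\exp_{x_Q}^{-1},\qquad g_k|_Q:=\psi_Q^*\euc,\qquad D:=\psi_Q(Q).
\]
The maps $\psi_Q$ are uniformly bi-Lipschitz, and they and their inverses are uniformly bounded in $C^2$. Also $g_k=(1-\theta_k)^2(g+O(r_k^2))$, which gives the claims about $g_k$.

For $k\ge1$, let $Q'\in\Q_{k-1}$ be the cube containing $Q$, and put $f_Q=\psi_{Q'}\circ\psi_Q^{-1}$ on $\overline D$. On $Q$, in both systems of normal coordinates, the metric is Euclidean up to $O(r_{k-1}^2)$ and the Christoffel symbols are $O(r_{k-1})$. Hence $D^2f_Q=O(r_{k-1})$, and the singular values of $df_Q$ are
\[
\frac{1-\theta_{k-1}}{1-\theta_k}+O(r_{k-1}^2).
\]
With $\delta=\theta_{k-1}/4$, the fraction lies in $[1-4\delta,1-3\delta]$, because $\theta_k\le\theta_{k-1}/4$. For $k=0$ we put $f_Q=f\circ\psi_Q^{-1}$.

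\emph{Step 2: definition of the maps.}
Take a Whitney triangulation of $D$. This is a locally finite triangulation whose simplices $\Delta$ have finitely many shapes up to similarity, with $\diam\Delta$ comparable to $\dist(\Delta,\partial D)$. It is obtained by triangulating the Whitney cubes of $D$ compatibly.

Let $\bar f$ be the piecewise affine interpolant of $f_Q$. For $k\ge1$ we have $|d\bar f-df_Q|=O(r_kr_{k-1})$. So for large $C_0$, the singular values of $d\bar f$ lie in $[1-5\delta,1-\delta]$, and we take $\Lambda=5$. For $k=0$ and small $r_0$, they are at most $1-\delta$ for some $\delta>0$ depending on $f$ and $g$, and we take $\Lambda=1/\delta$.

Replace $\bar f$ in each simplex by the map of Lemma~\ref{lem:block}, translated appropriately. This gives a locally Lipschitz map $H$ on $D$, with $dH\in O(n)$ almost everywhere and
\begin{equation}\label{eq:close}
|H(x)-f_Q(x)|\le C\delta\dist(x,\partial D).
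\end{equation}
Thus $H$ extends continuously by $f_Q$ to $\partial D$. For $k\ge1$ the map $f_Q$ is uniformly bi-Lipschitz and $\delta$ is small, so \eqref{eq:close} gives $H(D)\subset f_Q(D)=\psi_{Q'}(Q)$. On $\overline Q$ we define
\[
F_0:=H\circ\psi_Q,\qquad F_k:=\psi_{Q'}^{-1}\circ H\circ\psi_Q\quad(k\ge1).
\]
On $\partial Q$ these maps equal $f$ and $\id$ respectively, so they fit together to Lipschitz maps on $\overline\Omega$. Parts 1 and 2 follow from the construction and \eqref{eq:close}.

\emph{Step 3: multiplicity.}
Let $k\ge1$, and suppose that $H(x)=H(x')$ with $x,x'\in D$. By \eqref{eq:close},
\[
|x-x'|\le C\delta\big(\dist(x,\partial D)+\dist(x',\partial D)\big).
\]
As $\delta$ is small, the preimages of a point therefore meet a bounded number of simplices. If $x$ and $x'$ lie in the same open simplex, part 1 of Lemma~\ref{lem:block} gives $|x-x'|\le2\delta(\varrho(x)+\varrho(x'))$, so $x'\in B(x,\varrho(x)/24)$. This ball consists of boundedly many pieces, and $H$ is injective on the closure of each.

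Hence, outside a null set, $F_k$ is at most $C$-to-one. Its Jacobian is bounded away from zero, so the area formula gives part 3. The constant does not depend on $r_0$, $\lambda$ or $k$.

\emph{Step 4: the creases.}
From now on constants may also depend on $f$, $r_0$ and $\lambda$. Let $K_k$ be the union, over $Q\in\Q_k$, of $\partial Q$ and of the sets $\psi_Q^{-1}(\partial\Delta)$. The simplices of diameter about $d$ lie within $Cd$ of $\partial D$, so they fill at most a fraction $Cd/r_k$ of $D$. In each of them, the points within $t$ of its boundary fill at most a fraction $C\min\{1,t/d\}$. Summing over dyadic $d\le Cr_k$ gives
\[
|N_{t_{k,j}}(K_k)|\le C(1+j)2^{-j}\le C2^{-9j/10}.
\]

Write $t=t_{k,j}$, and let $c>0$ be small. Choose a maximal $ct$-separated set $\{x_i\}$ in the layer $\{x\in\Omega:t/2<\varrho_k(x)\le t\}$. By the last estimate it has at most $Ct^{-n}2^{-9j/10}$ points. For each $x_i$, take the hyperplanes that Lemma~\ref{lem:block} provides at $\psi_Q(x_i)$, pull them back by $\psi_Q$, and intersect them with $\overline{B(x_i,3ct)}$. Let $\Sigma_{k,j}$ be the union of all these pieces of hypersurfaces. For $a\le t$, the $a$-neighborhood of each piece has measure at most $Cat^{n-1}$. This completes the proof of \eqref{eq:sizes}.

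Each $x$ in the layer is within $ct$ of some $x_i$. Under the assumptions of 4(b), the ball $\overline{B(x,\ell)}$ lies in $\overline{B(x_i,2ct)}$ and avoids the corresponding hypersurfaces. So $H$ is a single Euclidean isometry on its image under $\psi_Q$, and 4(b) follows.

Property 4(a) is trivial for $k=0$, since $C$ may depend on $r_0$. Let $k\ge1$, so that $\delta\le Cr_k^2$. If $\dist(x,\Sigma_{k,j})>C\delta t$, then part 3 of Lemma~\ref{lem:block} shows that $dH$ equals, at $\psi_Q(x)$, the orthogonal polar factor of $d\bar f$. This factor differs from $df_Q$ by $O(\delta)$. Since $\psi_{Q'}^{-1}\circ f_Q\circ\psi_Q=\id$, we conclude from \eqref{eq:close} that $dF_k(x)=\Id+O(\delta)$.
\end{proof}

\begin{remark}
If $g=\euc$, we can take $\psi_Q=\id$, and then $F_0$ is itself isometric. The exponent $9/10$ in \eqref{eq:sizes} can be replaced by any $\alpha<1$. The differential $dF_0$ is then constant on $B(x,\ell)$ for all $x$ outside a set of measure $O(\ell^\alpha)$. Hence $F_0\in W^{1+s,p}$ for all $sp<1$.
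\end{remark}

{\footnotesize
\begin{thebibliography}{DMP08}

\bibitem[BBM00]{BBM00} J.~Bourgain, H.~Brezis, and P.~Mironescu, \emph{Lifting in Sobolev spaces}, J. Anal. Math. \textbf{80} (2000), 37--86.

\bibitem[CDS12]{CDS12} S.~Conti, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Nonlinear Partial Differential Equations, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem[CET94]{CET94} P.~Constantin, W.~E, and E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem[CS06]{CS06} S.~Conti and B.~Schweizer, \emph{Rigidity and Gamma convergence for solid-solid phase transitions with $SO(2)$ invariance}, Comm. Pure Appl. Math. \textbf{59} (2006), 830--868.

\bibitem[DMP08]{DMP08} B.~Dacorogna, P.~Marcellini, and E.~Paolini, \emph{Lipschitz-continuous local isometric immersions: rigid maps and origami}, J. Math. Pures Appl. \textbf{90} (2008), 66--81.

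\bibitem[DS17]{DS17} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr., \emph{High dimensionality and $h$-principle in PDE}, Bull. Amer. Math. Soc. \textbf{54} (2017), 247--282.

\bibitem[FJM02]{FJM02} G.~Friesecke, R.~D. James, and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem[Gro86]{Gro86} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[Ise18]{Ise18} P.~Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018), 871--963.

\bibitem[JL13]{JL13} R.~L. Jerrard and A.~Lorent, \emph{On multiwell Liouville theorems in higher dimension}, Adv. Calc. Var. \textbf{6} (2013), 247--298.

\bibitem[KSS15]{KSS15} B.~Kirchheim, E.~Spadaro, and L.~Sz\'ekelyhidi, Jr., \emph{Equidimensional isometric maps}, Comment. Math. Helv. \textbf{90} (2015), 761--798.

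\bibitem[LB11]{LB11} R.~J. Lang and A.~Bateman, \emph{Every spider web has a simple flat twist tessellation}, Origami$^5$, CRC Press, 2011.

\bibitem[LP11]{LP11} M.~Lewicka and M.~R. Pakzad, \emph{Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics}, ESAIM Control Optim. Calc. Var. \textbf{17} (2011), 1158--1173.

\bibitem[Min62]{Min62} G.~J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. \textbf{29} (1962), 341--346.

\bibitem[MS19]{MS19} C.~Maor and A.~Shachar, \emph{On the role of curvature in the elastic energy of non-Euclidean thin bodies}, J. Elasticity \textbf{134} (2019), 149--173.

\bibitem[Pet11]{Pet11} A.~Petrunin, \emph{On intrinsic isometries to Euclidean space}, St. Petersburg Math. J. \textbf{22} (2011), 803--812.

\bibitem[Pet26]{Pet26} A.~Petrunin, \emph{Milnor's cartography problem}, arXiv:2608.20265.

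\bibitem[RTZ19]{RTZ19} A.~R\"uland, J.~M. Taylor, and C.~Zillinger, \emph{Convex integration arising in the modelling of shape-memory alloys: some remarks on rigidity, flexibility and some numerical implementations}, J. Nonlinear Sci. \textbf{29} (2019), 2137--2184.

\bibitem[RZZ18]{RZZ18} A.~R\"uland, C.~Zillinger, and B.~Zwicknagl, \emph{Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\operatorname{int}(K^{lc})$}, SIAM J. Math. Anal. \textbf{50} (2018), 3791--3841.

\end{thebibliography}
}

\end{document}
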